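\documentclass[10pt, leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\newtheorem{agreement}{Agreement}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IE}{\mathbb{E}}
\renewcommand{\L}{\mathrm{L}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\C}{\mathrm{C}}
\newcommand{\Hi}{\mathrm{H}^\infty}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
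\newcommand{\fp}{\mathfrak{p}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dist}{d}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}

\title[Automatic boundedness of the $\Hi$-calculus]{Extendability, kernel bounds, and automatic boundedness of the $\Hi$-calculus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega\subseteq\IR^d$. We prove that a sectorial operator in $\L^2(\Omega)$ has a bounded $\Hi$-calculus as soon as its resolvents decay off the diagonal, gain some integrability, and are locally compact, uniformly in the scale. No accretivity, cancellation, or smoothness is assumed. In particular, the negative generator of every strongly continuous semigroup with Gaussian or Poisson upper bounds has a bounded $\Hi$-calculus. For boundary value problems posed in a Sobolev space with an extension operator, such as $\W^{k,2}_D(\Omega)$, the resolvent estimate alone yields the calculus. This covers parameter-elliptic problems with merely continuous top-order coefficients as well as mixed problems with indefinite weights.
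\end{abstract}

\maketitle

\section{Introduction}
\label{Sec: Intro}

\noindent Bechtel, Brown, Haller-Dintelmann, and Tolksdorf~\cite{BBHT} constructed an extension operator for the spaces $\W^{k,p}_D(\Omega)$ of Sobolev functions that vanish on a part $D$ of the boundary. A principal use of this operator is in the functional calculus of rough boundary value problems. It enters the solution of the Kato problem for mixed conditions in~\cite{BEH}, which goes through the $\Hi$-calculus of a first-order system, and the recent solution for Robin conditions in~\cite{BR}. We ask how much an extension operator gives by itself. Suppose that a boundary value problem satisfies the natural resolvent estimate and that its solutions can be extended. Must its $\Hi$-calculus be bounded?

For abstract operators on Hilbert spaces, resolvent estimates do not suffice, as McIntosh and Yagi showed~\cite{MY}. For differential operators, every known route to the calculus uses more structure. One route is accretivity of the operator. A second is a $T(b)$ argument, with test functions that come from accretivity of the coefficients~\cite{CMM, AHLMT, AKM}; see~\cite{MN, DO} for multiplicative perturbations of elliptic operators. A third, going back to Seeley~\cite{Seeley}, is comparison with constant coefficients. On $\IR^d$ it is enough that the top-order coefficients are uniformly continuous~\cite{DS}, but the theorem of Denk, Dore, Hieber, Pr\"uss, and Venni~\cite{DDHPV} for general boundary conditions requires them to be H\"older continuous.

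Bounds on the heat kernel have so far served a different purpose. They yield maximal regularity~\cite{HP}, and by theorems of Duong and Robinson~\cite{DR}, Duong and McIntosh~\cite{DM}, and Blunck and Kunstmann~\cite{BK} they carry a bounded $\Hi$-calculus from $\L^2$ to $\L^p$. In these theorems the calculus on $\L^2$ is a hypothesis, which has to be checked by other means.

We show that, for pointwise kernel bounds on subsets of $\IR^d$, this hypothesis always holds. The same argument answers the question above in the affirmative.

\begin{definition}
A closed, densely defined operator $L$ in a Hilbert space is \emph{sectorial} if $1+tL$ is invertible for all $t>0$ with uniformly bounded inverses. It then has a sectoriality angle $\omega<\pi$. If $L$ is also injective, we say that it has a \emph{bounded $\Hi$-calculus} if for every $\mu\in(\omega,\pi)$ we have $\|\varphi(L)\|\le C_\mu\|\varphi\|_\infty$ for all bounded holomorphic functions $\varphi$ on the sector $|\arg\zeta|<\mu$.
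\end{definition}

\begin{theorem}
\label{Thm: Main}
Let $\Omega\subseteq\IR^d$ be measurable, let $\cK$ be a separable Hilbert space, and let $L$ be a sectorial operator in $\L^2(\Omega;\cK)$ that satisfies Assumption~\ref{Ass: Main} on all scales below $\rho_*\in(0,\infty]$. Then $\eps+L$ has a bounded $\Hi$-calculus for every $\eps>0$. If $\rho_*=\infty$ or if $L$ is invertible, then $L$ has a bounded $\Hi$-calculus.
\end{theorem}

The assumption consists of three size conditions on the resolvent. Here are the two main consequences.

\begin{corollary}
\label{Cor: Kernel}
Let $\Omega\subseteq\IR^d$ be measurable and let $-L$ generate a strongly continuous semigroup on $\L^2(\Omega;\IC^N)$. Suppose that $e^{-tL}$ has an integral kernel $K_t$ and that for some $C,m,\gamma>0$,
\begin{align}
\label{Eq: Poisson}
 |K_t(x,y)|\le C\,t^{-d/m}\Bigl(1+\frac{|x-y|}{t^{1/m}}\Bigr)^{-d-\gamma}\qquad(t>0,\ x,y\in\Omega).
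\end{align}
Then $L$ has a bounded $\Hi$-calculus.
\end{corollary}

Let $\Omega$ be open and $k\ge1$. Call a subspace $V\subseteq\W^{k,2}(\Omega;\IC^N)$ \emph{extendable} if there is a linear extension operator $\mathcal{E}\colon V\to\W^{k,2}(\IR^d;\IC^N)$ that is bounded for the $\L^2$-norms and for the $\W^{k,2}$-norms. By~\cite[Thm.~1.2]{BBHT}, the space $\W^{k,2}_D(\Omega)$ is extendable in the geometric setting of~\cite[Ass.~2.1]{BBHT}.

\begin{corollary}
\label{Cor: Extension}
Let $L$ be sectorial in $\L^2(\Omega;\IC^N)$, with domain contained in an extendable subspace of $\W^{k,2}(\Omega;\IC^N)$. Suppose that for some $m>0$ and all small $\rho>0$ the resolvents $R_\rho=(1+\rho^mL)^{-1}$ satisfy the off-diagonal bound~\eqref{Eq: OD} below and $\|R_\rho f\|_{\W^{k,2}(\Omega)}\le C\rho^{-k}\|f\|_2$. Then $1+L$ has a bounded $\Hi$-calculus.
\end{corollary}

For differential operators the off-diagonal bound follows from the resolvent estimate. We obtain in this way the $\L^2$-calculus for parameter-elliptic boundary value problems with continuous top-order coefficients (Example~\ref{Ex: BVP}) and for mixed problems with weights that need not be accretive (Example~\ref{Ex: Mixed}). We also deduce the calculus on $\L^p$ from kernel bounds alone (Corollary~\ref{Cor: Lp}), and we characterize when the eigenfunctions of an indefinite mixed problem form a Riesz basis (Corollary~\ref{Cor: Riesz}).

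\subsection*{Outline of the article}
Section~\ref{Sec: Setting} contains the assumption and reduces Theorem~\ref{Thm: Main} to a quadratic estimate. In Section~\ref{Sec: Examples} we verify the assumption in the situations above and give a counterexample.

The proof has two parts. In Sections~\ref{Sec: Weights} and~\ref{Sec: Projections} we build a tree of weights, and on it an increasing sequence of orthogonal projections that have bounded rank at each node and almost reproduce the range of the resolvent. These projections replace the dyadic averages of the $T(b)$ method, which are of no use for kernels without smoothness. In Section~\ref{Sec: Local} we solve a family of minimization problems at each node. For small values of a parameter, the minimizers obey a quadratic estimate by Pythagoras' theorem. Because the rank is bounded, we can extrapolate this estimate to the parameter value $\infty$, where the problem is no longer a minimization and describes the resolvent of $L$. The proof ends in Section~\ref{Sec: Conclusion}, and Section~\ref{Sec: Additional} contains the remaining corollaries.

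Several ideas are borrowed. Bounding a dimension by volume contraction follows Colding and Minicozzi~\cite{CM} and Kleiner~\cite{Kleiner}. The selection in Lemma~\ref{Lem: Lists} is a greedy algorithm of the kind studied in~\cite{Greedy}. Summing additivity defects of an energy is familiar from homogenization~\cite{AS}, and Lemma~\ref{Lem: Rational} is in the spirit of rational Krylov methods~\cite{Ruhe}. The model for Proposition~\ref{Prop: Variation} is the estimate for adapted martingales of Coifman, Jones, and Semmes~\cite{CJS}.

\subsection*{Notation}
Throughout, $d\ge1$ and $H=\L^2(\Omega;\cK)$, with norm $\|\cdot\|$ and inner product $(\cdot,\cdot)$. Elements of $H$ are extended by zero to $\IR^d$. For a weight $w$ we put $(f,g)_w=\int\langle f,g\rangle_\cK\,w\d y$ and $\|f\|_w^2=(f,f)_w$. Cubes are axis-parallel, $c_Q$ is the center of $Q$, and $\lambda Q$ is the concentric dilate. The distance of two sets is $\dist(\cdot,\cdot)$.

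\section{Resolvents and quadratic estimates}
\label{Sec: Setting}

\subsection{The assumption}
Let $L$ be sectorial in $H$. Fix $m>0$, to be thought of as the order of $L$, and put
\begin{align*}
 R_\rho\coloneqq(1+\rho^mL)^{-1}\qquad(\rho>0).
\end{align*}

\begin{assumption}
\label{Ass: Main}
There are $C,\gamma>0$, $q\in(2,\infty)$, and a function $\kappa\colon(0,1)\to\mathbb{N}$ such that for all $0<\rho<\rho_*$ and all cubes $Q,Q'$ of sidelength $\rho$,
\begin{align}
 \|\one_QR_\rho\one_{Q'}\|&\le C\bigl(1+\dist(Q,Q')/\rho\bigr)^{-d-\gamma},\tag{OD}\label{Eq: OD}\\
 \|R_\rho f\|_{\L^q}&\le C\rho^{d/q-d/2}\|f\|\qquad(f\in H),\tag{HI}\label{Eq: HI}\\
 \inf_{\operatorname{rank}F\le\kappa(\eps)}\|\one_QR_\rho-F\|&<\eps\qquad(0<\eps<1).\tag{LC}\label{Eq: LC}
\end{align}
\end{assumption}

\begin{remark}
\label{Rem: Assumption}
\begin{enumerate}
\item The assumption is preserved, with the same constants, if we dilate $\IR^d$ and rescale $L$ and $\rho_*$ accordingly. In any single estimate we may therefore take one scale equal to $1$.
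\item Nothing like~\eqref{Eq: HI} is required of $L^*$.
\item If $\rho_*=\infty$, then $L$ is injective. To see this, let $\rho\to\infty$ in~\eqref{Eq: HI}.
\item Condition~\eqref{Eq: LC} excludes operators with a large null space, such as the first-order systems in~\cite{BEH}. We make no claim about those.
\end{enumerate}
\end{remark}

\subsection{Quadratic estimates}
McIntosh's theorem~\cite{McIntosh, ADM} states that an injective sectorial operator $L$ in a Hilbert space has a bounded $\Hi$-calculus if and only if
\begin{align}
\label{Eq: McIntosh}
 \int_0^\infty\bigl(\|\psi(tL)f\|^2+\|\psi(tL)^*f\|^2\bigr)\frac{\d t}{t}\le C\|f\|^2,\qquad\psi(\zeta)=\frac{\zeta}{(1+\zeta)^2},
\end{align}
holds for all $f$. Put $\Psi_\rho\coloneqq\psi(\rho^mL)=R_\rho(1-R_\rho)$. What we shall prove is the following.

\begin{proposition}
\label{Prop: QE}
Under Assumption~\ref{Ass: Main} we have
\begin{align*}
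 \int_0^{\rho_*}\bigl(\|\Psi_\rho f\|^2+\|\Psi_\rho^*f\|^2\bigr)\frac{\d\rho}{\rho}\le C'\|f\|^2\qquad(f\in H),
\end{align*}
where $C'$ depends only on $d$, $m$, $C$, $\gamma$, $q$, and $\kappa$.
\end{proposition}

\section{Comparison with other results and examples}
\label{Sec: Examples}

\noindent Corollaries~\ref{Cor: Kernel} and~\ref{Cor: Extension} follow from Theorem~\ref{Thm: Main} and the next two propositions.

\begin{proposition}
\label{Prop: Kernel}
In the setting of Corollary~\ref{Cor: Kernel}, the operator $L$ is sectorial and satisfies Assumption~\ref{Ass: Main} with $\rho_*=\infty$.
\end{proposition}

\begin{proof}
The semigroup is bounded by Young's inequality, so $L$ is sectorial. Since~\eqref{Eq: Poisson} is dilation invariant, it suffices to consider $R_1=\int_0^\infty e^{-t}e^{-tL}\d t$. If $\dist(Q,Q')\ge1$, then $|K_t|\le Ct^{\gamma/m}\dist(Q,Q')^{-d-\gamma}$ on $Q\times Q'$. This gives~\eqref{Eq: OD}.

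The norm of $e^{-tL}\colon\L^2\to\L^q$ is at most a multiple of $t^{-(d/m)(1/2-1/q)}$. This is integrable at $0$ if $q$ is close to $2$, and~\eqref{Eq: HI} follows.

Finally, the Hilbert--Schmidt norm of $\one_Qe^{-tL}$ is at most a multiple of $N^{1/2}t^{-d/2m}$. Splitting the integral at $t=\tau$, we write $\one_QR_1$ as an operator of norm $O(\tau)$ plus an operator of Hilbert--Schmidt norm at most $C_\tau$. The $j$-th singular value of the latter is at most $C_\tau j^{-1/2}$, which proves~\eqref{Eq: LC}.
\end{proof}

\begin{proposition}
\label{Prop: Extension}
In the setting of Corollary~\ref{Cor: Extension}, Assumption~\ref{Ass: Main} holds for some $\rho_*>0$.
\end{proposition}

\begin{proof}
The function $U=\mathcal{E}R_\rho f$ satisfies $\|U\|_2+\rho^k\|\nabla^kU\|_2\le C\|f\|$ on $\IR^d$, and hence also $\rho\|\nabla U\|_2\le C\|f\|$. The Gagliardo--Nirenberg inequality gives~\eqref{Eq: HI} for $q$ close to $2$. Divide $Q$ into $j^d$ equal subcubes and replace $U$ on each of them by its mean. This defines an operator of rank at most $Nj^d$. By Poincar\'e's inequality it differs from $\one_QR_\rho$ by $O(1/j)$.
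\end{proof}

In the next two examples we get~\eqref{Eq: OD} from Davies' method of exponential weights. Put $\|u\|_{k,\rho}\coloneqq\sum_{|\beta|\le k}\rho^{|\beta|}\|\partial^\beta u\|$. On an extendable space and for $\rho\le1$, this norm is uniformly equivalent to $\|u\|+\rho^k\|u\|_{\W^{k,2}}$. Consider real functions $\phi\in\C_b^\infty(\IR^d)$ with
\begin{align}
\label{Eq: phi}
 \rho^{|\beta|}\|\partial^\beta\phi\|_\infty\le\eps\qquad(1\le|\beta|\le m).
\end{align}
If for one $\eps>0$ the operators $e^\phi R_\rho e^{-\phi}$ are bounded uniformly in $\phi$ and $\rho$, then~\eqref{Eq: OD} holds with exponential decay. Indeed, take for $\phi$ a small multiple of $\dist(\cdot,Q')/\rho$, truncated and mollified at scale $\rho$. We call a function space \emph{local} if it is invariant under multiplication by $\C_b^\infty(\IR^d)$.

\begin{example}[General boundary conditions]
\label{Ex: BVP}
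Let $\mathcal{A}=\sum_{|\beta|\le m}a_\beta\partial^\beta$ have bounded measurable matrix coefficients. Let $\mathcal{B}_i$ be finitely many differential operators of orders $m_i<m$ with coefficients in $\W^{m-m_i,\infty}(\Omega)$. Let $V\subseteq\W^{m,2}(\Omega;\IC^N)$ be local and extendable, and let $V_i\subseteq\W^{m-m_i,2}(\Omega)$ be local. Typically, $V_i$ consists of the functions with vanishing trace on some part of $\partial\Omega$. Define $L$ as the restriction of $\mathcal{A}$ to $\{u\in V:\mathcal{B}_iu\in V_i\text{ for all }i\}$. Suppose that $L$ is sectorial and that for small $\rho$ we have Agmon's estimate
\begin{align}
\label{Eq: Agmon}
 \|u\|_{m,\rho}\le C\|u+\rho^m\mathcal{A}u\|+C\sum_i\rho^{m_i}\|g_i\|_{m-m_i,\rho}\qquad(u\in V,\ g_i\in\mathcal{B}_iu+V_i).
\end{align}
\emph{Then $1+L$ has a bounded $\Hi$-calculus.}

To see this, apply~\eqref{Eq: Agmon} to $u=e^\phi R_\rho e^{-\phi}f$ and $g_i=(\mathcal{B}_i-e^\phi\mathcal{B}_ie^{-\phi})u$. We have $u+\rho^m\mathcal{A}u=f+\rho^m(\mathcal{A}-e^\phi\mathcal{A}e^{-\phi})u$. By the Leibniz rule and~\eqref{Eq: phi}, the right-hand side of~\eqref{Eq: Agmon} is at most $C\|f\|+C\eps\|u\|_{m,\rho}$. For small $\eps$ we get $\|u\|_{m,\rho}\le C\|f\|$, and Corollary~\ref{Cor: Extension} applies.

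For parameter-elliptic problems with the Lopatinskii--Shapiro condition on a smooth bounded domain, estimate~\eqref{Eq: Agmon} and sectoriality of a translate of $L$ are classical and need only continuity of the top-order coefficients, see~\cite{Agmon} and~\cite[Sec.~3.2]{Lunardi}. So the H\"older condition of~\cite{DDHPV} is not needed in $\L^2$.

If there are no operators $\mathcal{B}_i$ and $V$ is closed, then~\eqref{Eq: Agmon} follows from sectoriality and the closed graph theorem. Hence, \emph{$1+L$ has a bounded $\Hi$-calculus whenever $L$ is a sectorial differential operator of order $m$ with bounded coefficients whose domain is a closed, local, and extendable subspace of $\W^{m,2}$}. For $(1+ig')^{-1}\frac{\mathrm d}{\mathrm dx}$ on $\IR$, with $g$ real and Lipschitz, the argument works on all scales. Proposition~\ref{Prop: QE} is then the quadratic estimate that gives boundedness of the Cauchy integral on Lipschitz graphs~\cite{CMM}.
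\end{example}

\begin{example}[Mixed conditions and rough weights]
\label{Ex: Mixed}
Let $V\subseteq\W^{k,2}(\Omega;\IC^N)$ be closed, local, extendable, and dense in $\L^2$, for instance $V=\W^{k,2}_D(\Omega)$ as in~\cite{BBHT}. Let
\begin{align*}
 a(u,v)=\sum_{|\beta|,|\beta'|\le k}(a_{\beta\beta'}\partial^\beta u,\partial^{\beta'}v)
\end{align*}
have bounded coefficients and satisfy $\Re a(u,u)\ge c\|u\|^2_{\W^{k,2}}$ on $V$. Write $A$ for the associated operator $V\to V^*$ and for its part in $\L^2$. Let $b$ be any bounded matrix function with bounded inverse. \emph{If $L=b^{-1}A$ is sectorial, then it has a bounded $\Hi$-calculus.}

Take $m=2k$ and $\rho\le1$, and give $V$ the norm $\|\cdot\|_{k,\rho}$. Testing the equation for $R_\rho f$ with $R_\rho f$ shows that $R_\rho\colon\L^2\to V$ is uniformly bounded. By the Lax--Milgram lemma, so is $S=(1+\rho^{m}A)^{-1}\colon V^*\to V$. Hence
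\begin{align*}
 (b+\rho^mA)^{-1}=S+R_\rho b^{-1}(1-b)S\colon V^*\to V
\end{align*}
is uniformly bounded. By the Leibniz rule, $\rho^m(e^\phi Ae^{-\phi}-A)\colon V\to V^*$ has norm $O(\eps)$. A Neumann series now bounds $e^\phi R_\rho e^{-\phi}$. As $L$ is invertible, Proposition~\ref{Prop: Extension} and Theorem~\ref{Thm: Main} give the claim.
\end{example}

\begin{example}[Compactness is needed]
By~\cite{MY} there is an invertible sectorial operator $A$ of angle less than $\pi/2$ in $\cK=\ell^2$ that has no bounded $\Hi$-calculus. Let $\Delta$ be the Neumann Laplacian on $(0,1)$ and define $L$ in $\L^2((0,1);\cK)$ by $e^{-tL}=e^{t\Delta}\otimes e^{-tA}$. Since $e^{-tA}$ decays exponentially, the kernel satisfies~\eqref{Eq: Poisson} in operator norm. So~\eqref{Eq: OD} and~\eqref{Eq: HI} hold as in Proposition~\ref{Prop: Kernel}. But $L$ acts as $A$ on constant functions, and thus has no bounded $\Hi$-calculus. Therefore~\eqref{Eq: LC} cannot be omitted, and Corollary~\ref{Cor: Kernel} fails for $N=\infty$.
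\end{example}

\section{Weights and paths}
\label{Sec: Weights}

\begin{agreement}
In Sections~\ref{Sec: Weights} to~\ref{Sec: Conclusion}, Assumption~\ref{Ass: Main} is in force. The symbols $\lesssim$ and $\simeq$ hide constants that depend only on $d$, $m$, $C$, $\gamma$, $q$, and $\kappa$. We assume $\gamma\le1$, put $\alpha\coloneqq\gamma/2$, and fix an integer $r\ge1$ with $2mr>d$.
\end{agreement}

Interpolating between~\eqref{Eq: OD} and~\eqref{Eq: HI} by H\"older's inequality and decreasing $q>2$, we may also assume
\begin{align}
\label{Eq: ODq}
 \rho^{d/2-d/q}\|R_\rho(\one_{Q'}f)\|_{\L^q(Q)}\lesssim\bigl(1+\dist(Q,Q')/\rho\bigr)^{-d-\alpha}\|f\|_{\L^2(Q')}.
\end{align}

\subsection*{Weighted estimates}
Let $p_\rho$ be the $\alpha$-stable probability density on $\IR^d$, with Fourier transform $e^{-(\rho|\xi|)^\alpha}$. We use the following facts:
\begin{align}
\label{Eq: Stable}
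 p_\rho(x)\simeq\frac{\rho^\alpha}{(\rho+|x|)^{d+\alpha}},\qquad|\nabla p_\rho|\lesssim\frac{p_\rho}{\rho},\qquad p_\sigma*p_\rho=p_{(\sigma^\alpha+\rho^\alpha)^{1/\alpha}}.
\end{align}
The first is classical~\cite{BG}. The second follows from it, since by subordination $\nabla p_1(x)$ equals $-2\pi x$ times the stable density in dimension $d+2$, evaluated at radius $|x|$. In particular, $p_\sigma*p_\rho\simeq p_\rho$ for $\sigma\le\rho$.

\begin{lemma}
\label{Lem: Weighted}
Let $0<\sigma\le\rho<\rho_*$ and $w=\mu*p_\rho$, where $\mu\ne0$ is a finite positive measure. For $f,g\in H$ we have
\begin{align}
 \|R_\sigma f\|_w+\|R_\sigma^*f\|_w&\lesssim\|f\|_w,\label{Eq: Wbound}\\
 \sigma^{d-2d/q}\sum_Qw(c_Q)\|R_\sigma f\|^2_{\L^q(Q)}&\lesssim\|f\|_w^2,\label{Eq: Wq}\\
 |(R_\sigma f,g)_w-(f,R_\sigma^*g)_w|&\lesssim(\sigma/\rho)^\alpha\|f\|_w\|g\|_w,\label{Eq: Comm}
\end{align}
where $Q$ runs through a tiling of $\IR^d$ by cubes of sidelength $\sigma$.
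\end{lemma}

\begin{proof}
Put $w_Q=w(c_Q)$ and $k_{Q,Q'}=(1+|c_Q-c_{Q'}|/\sigma)^{-d-\alpha}$. We have $w\simeq w_Q$ on $Q$. Since $p_\sigma*w\simeq w$,
\begin{align}
\label{Eq: Schur}
 \sum_Qk_{Q,Q'}(w_Q+w_{Q'})\lesssim w_{Q'}.
\end{align}
By~\eqref{Eq: OD} and the Cauchy--Schwarz inequality, $\|R_\sigma f\|_{\L^2(Q)}^2\lesssim\sum_{Q'}k_{Q,Q'}\|f\|^2_{\L^2(Q')}$. The same bound holds for $R_\sigma^*$ and, by~\eqref{Eq: ODq}, for the rescaled $\L^q(Q)$-norm of $R_\sigma f$. Multiplying by $w_Q$ and summing gives~\eqref{Eq: Wbound} and~\eqref{Eq: Wq}.

By~\eqref{Eq: Stable}, the oscillation of $w$ on $Q\cup Q'$ is at most a multiple of
\begin{align*}
 \min\Bigl(1,\frac{\sigma+|c_Q-c_{Q'}|}{\rho}\Bigr)(w_Q+w_{Q'})\le\Bigl(\frac{\sigma+|c_Q-c_{Q'}|}{\rho}\Bigr)^\alpha(w_Q+w_{Q'}).
\end{align*}
Constants commute with $R_\sigma$, and $\gamma=2\alpha$. So~\eqref{Eq: OD} yields
\begin{align*}
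 \|\one_Q(wR_\sigma-R_\sigma w)\one_{Q'}\|\lesssim(\sigma/\rho)^\alpha k_{Q,Q'}(w_Q+w_{Q'}).
\end{align*}
The left-hand side of~\eqref{Eq: Comm} is $|((wR_\sigma-R_\sigma w)f,g)|$. Decompose $f$ and $g$ along the tiling and use the Cauchy--Schwarz inequality and~\eqref{Eq: Schur}.
\end{proof}

\subsection*{A tree of weights}
Fix $\rho_0\in(0,\rho_*)$ and an integer $J\ge1$. No constant will depend on them. Let $\Lambda\ge2$ be a parameter and $\rho_j\coloneqq\Lambda^{-j}\rho_0$. For each $j$, fix a tiling of $\IR^d$ by cubes of sidelength $\rho_j$.

A \emph{node} of generation $j\le J$ is a sequence $z=(Q_0,\dots,Q_j)$, where $Q_i$ is any cube of the $i$-th tiling. The cubes need not be nested. We write $\cN_j$ for the set of these nodes and $x_z$ for the center of $Q_j$. The \emph{children} of $z$ are the nodes $z'=(z,Q_{j+1})$, and $\sum_{z'}$ always means the sum over the children of $z$. Define measures and weights by
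\begin{align*}
 \mu_{(Q_0)}=\one_{Q_0}\d y,\qquad\mu_{(z,Q_{j+1})}=\one_{Q_{j+1}}\cdot(\mu_z*p_{\sigma_j})\d y,\qquad w_z=\mu_z*p_{\rho_j},
\end{align*}
where $\sigma_j^\alpha=\rho_j^\alpha-\rho_{j+1}^\alpha$. Let $|z|\in(0,\infty)$ be the total mass of $\mu_z$. By~\eqref{Eq: Stable},
\begin{align}
\label{Eq: Tree}
 \sum_{z'}w_{z'}=w_z,\qquad\sum_{z\in\cN_j}w_z=1,\qquad w_z\simeq|z|\,p_{\rho_j}(\cdot-x_z).
\end{align}
We abbreviate $\|\cdot\|_z=\|\cdot\|_{w_z}$ and $(\cdot,\cdot)_z=(\cdot,\cdot)_{w_z}$.

The \emph{path space} is $\cN_J\times\IR^d$ with the measure $\sum_{z\in\cN_J}\delta_z\otimes w_z(y)\d y$. A point of this space determines nodes $z_k\in\cN_k$ for $0\le k\le J$, and we put $x_k=x_{z_k}$. We identify a node with the set of paths through it, which has measure $|z|$. In this way the generations form a filtration. Functions of $y\in\IR^d$ are regarded as functions on the path space. Then $\|f\|_z$ is the norm of $f$ in $\L^2(z;\cK)$, and we use the symbol $\|\cdot\|_z$ on all of that space. If $\IE_z$ denotes the average over $z\in\cN_j$, then
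\begin{align}
\label{Eq: Average}
 \IE_zF\simeq(p_{\rho_j}*F)(x_z)\qquad\text{for }F\ge0\text{ on }\IR^d.
\end{align}

\subsection*{A maximal estimate}
On $\dom(L^r)$ we introduce the Hilbertian norms
\begin{align*}
 |v|_{x,\rho}^2\coloneqq\sum_{l=0}^r\rho^{2ml}\bigl(p_\rho*|L^lv|^2\bigr)(x).
\end{align*}
The next lemma is the only place where~\eqref{Eq: HI} enters the proof of Proposition~\ref{Prop: QE}.

\begin{lemma}
\label{Lem: Maximal}
There is a constant $C_*\lesssim1$, independent of $\Lambda$, such that for $z\in\cN_j$ with $j<J$ and $v\in\dom(L^r)$,
\begin{align*}
 \IE_z\max_{j<k\le J}|v|^2_{x_k,\rho_{k-1}}\le C_*^2\,|v|^2_{x_z,\rho_j}.
\end{align*}
\end{lemma}

\begin{proof}
We may assume $\rho_j=1$. Let $F\ge0$, $k>j$, and $\rho_k\le\sigma\le1$. By~\eqref{Eq: Average} we have $(p_\sigma*F)(x_k)\simeq\IE_{z_k}(p_\sigma*F)$, and so
\begin{align}
\label{Eq: Mean}
 \IE_z\bigl[(p_\sigma*F)(x_k)\bigr]\simeq(p_1*F)(x_z).
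\end{align}
For the terms with $l\ge1$ we replace the maximum by a sum and use~\eqref{Eq: Mean} together with $\sum_{k>j}\rho_{k-1}^{2m}\lesssim1$.

For $l=0$ put $F=|v|^2$ and $F_Q=\one_QF$, where $Q$ runs through the unit cubes of the $j$-th tiling. By~\eqref{Eq: Stable},
\begin{align*}
 (p_{\rho_{k-1}}*F)(x_k)\lesssim\rho_{k-1}^\alpha(p_1*F)(x_k)+\sum_Q\one_{3Q}(x_k)\,(p_{\rho_{k-1}}*F_Q)(x_k).
\end{align*}
The first term can again be summed over $k$ by~\eqref{Eq: Mean}. Let $\mathcal{M}$ be the Hardy--Littlewood maximal operator. If $x_k\in3Q$, then the last cube $Q_k$ of $z_k$ lies in $5Q$. We also have $\IE_{z_k}\one_{Q_k}\gtrsim1$ and $(p_{\rho_{k-1}}*F_Q)(x_k)\lesssim\inf_{Q_k}\mathcal{M}F_Q$. Therefore
\begin{align*}
 \one_{3Q}(x_k)\,(p_{\rho_{k-1}}*F_Q)(x_k)\lesssim\IE_{z_k}(\one_{5Q})\cdot\IE_{z_k}(\one_{5Q}\mathcal{M}F_Q).
\end{align*}
Let $s=q/2>1$. By the inequalities of H\"older and Doob, the average over $z$ of the maximum in $k$ of the right-hand side is at most a multiple of
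\begin{align*}
 \bigl(\IE_z\one_{5Q}\bigr)^{1-1/s}\bigl(\IE_z[\one_{5Q}(\mathcal{M}F_Q)^s]\bigr)^{1/s}\lesssim p_1(x_z-c_Q)\,\|v\|^2_{\L^q(Q)}.
\end{align*}
Here we used that $\mathcal{M}$ is bounded on $\L^s(\IR^d)$. Sum over $Q$ and apply~\eqref{Eq: Wq} to $v=R_1(v+Lv)$.
\end{proof}

\section{Construction of the projections}
\label{Sec: Projections}

\noindent Write $\vol_{x,\rho}(v_1,\dots,v_n)$ for the square root of the Gram determinant of $v_1,\dots,v_n$ with respect to $|\cdot|_{x,\rho}$. It equals the product over $i$ of the distances from $v_i$ to $\spn(v_1,\dots,v_{i-1})$.

\begin{lemma}
\label{Lem: Volume}
There are an integer $n\lesssim1$ and a number $2\le\Lambda_0\lesssim1$ such that for all $x\in\IR^d$, $\rho<\rho_*$, and $v_1,\dots,v_n\in\dom(L^r)$,
\begin{align*}
 \vol_{x,\rho/\Lambda_0}(v_1,\dots,v_n)\le2^{-n}\vol_{x,\rho}(v_1,\dots,v_n).
\end{align*}
\end{lemma}

\begin{proof}
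We may assume $\rho=1$. Let $Q$ be the unit cube centered at $x$ and $w=p_1(\cdot-x)$.

\textbf{Step 1}. We claim that for each $\eps>0$ the estimate $\|R_1g\|_{\L^2(Q)}\le\eps\|g\|_w$ holds on a subspace of $H$ whose codimension is bounded in terms of $\eps$ and the data. Let $\lambda$ be a large odd integer. By~\eqref{Eq: OD} and the Cauchy--Schwarz inequality, $\|R_1(g-\one_{\lambda Q}g)\|_{\L^2(Q)}\lesssim\lambda^{-\alpha}\|g\|_w$. Fix $\lambda$ so that this is at most $\frac\eps2\|g\|_w$. We have $\|\one_{\lambda Q}g\|\le C_\lambda\|g\|_w$. By~\eqref{Eq: LC} there is an operator $F$ of controlled rank with $\|\one_QR_1-F\|\le\eps/(2C_\lambda)$. The kernel of $F\one_{\lambda Q}$ has the required property.

\textbf{Step 2}. By~\eqref{Eq: Stable} we have $p_{1/\Lambda_0}(\cdot-x)\lesssim\Lambda_0^{-\alpha}w+\Lambda_0^d\one_Q$. Hence
\begin{align*}
 |v|^2_{x,1/\Lambda_0}\lesssim\bigl(\Lambda_0^{-\alpha}+\Lambda_0^{d-2mr}\bigr)|v|^2_{x,1}+\Lambda_0^d\sum_{l<r}\|L^lv\|^2_{\L^2(Q)}.
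\end{align*}
For $l<r$ we have $L^lv=R_1g_l$, where $g_l=L^lv+L^{l+1}v$ satisfies $\|g_l\|_w\lesssim|v|_{x,1}$. Choose first $\Lambda_0$ large and then $\eps$ in Step~1 small. We obtain $|v|_{x,1/\Lambda_0}\le\frac14|v|_{x,1}$ on a subspace of $\dom(L^r)$ of codimension at most $n_0\lesssim1$, and $|v|_{x,1/\Lambda_0}\le C_1|v|_{x,1}$ for all $v$, where $1\le C_1\lesssim1$.

On any $n$-dimensional subspace, at most $n_0$ singular values of the identity between the two norms exceed $\frac14$. Their product is thus at most $C_1^{n_0}4^{n_0-n}$, and this is at most $2^{-n}$ for large $n$.
\end{proof}

From now on $\Lambda=\Lambda_0^\ell$ for an integer $\ell\ge1$, and $\eta\coloneqq2^{-\ell}$. Iterating the lemma gives
\begin{align}
\label{Eq: Volume}
 \vol_{x,\rho/\Lambda}(v_1,\dots,v_n)\le\eta^n\vol_{x,\rho}(v_1,\dots,v_n).
\end{align}
We can make $\eta$ as small as we like without changing $n$ or $C_*$.

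A \emph{list} is a linearly independent tuple $U=(u_1,\dots,u_p)$ in $\dom(L^r)$ with $0\le p<n$. The \emph{height} of $v\in\spn U$ is the least $i\ge0$ with $v\in\spn(u_1,\dots,u_i)$.

\begin{lemma}
\label{Lem: Lists}
Let $x\in\IR^d$ and $\rho<\rho_*$, and let $U$ be a list. There are a list $U'$ and a linear map $\pi\colon\dom(L^r)\to\spn U'$ with the following properties.
\begin{enumerate}
\item We have $|v-\pi v|_{x,\rho/\Lambda}\le\sqrt n\,\eta\,|v|_{x,\rho}$ for all $v\in\dom(L^r)$.
\item If $v\in\spn U$, then the height of $\pi v$ in $U'$ is at most the height of $v$ in $U$. It is strictly smaller if $\pi v\ne v$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof, orthogonality and unit length refer to $|\cdot|_{x,\rho}$, while distances and nearest points refer to $|\cdot|_{x,\rho/\Lambda}$.

Let $e_1,\dots,e_p$ be the Gram--Schmidt orthonormalization of $U$. Go through these vectors in order, and keep $e_i$ if its distance to the span of the vectors kept so far exceeds $\eta$. Afterwards, look for a unit vector that is orthogonal to $e_1,\dots,e_p$ and to all kept vectors and whose distance to the span of the kept vectors exceeds $\eta$. As long as there is one, keep it too and repeat. The kept vectors are orthonormal, so $n$ of them would violate~\eqref{Eq: Volume}. Thus the procedure stops, and the kept vectors, in their order, form a list $U'$.

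Let $\pi$ fix the kept vectors. Let it map a discarded $e_i$ to the nearest point in the span of the vectors kept before $e_i$. On the orthogonal complement of $\spn U+\spn U'$, let $\pi$ be the nearest point projection onto $\spn U'$. The error is at most $\eta$ on each of the at most $n-1$ discarded vectors, and at most $\eta$ on unit vectors of the complement. The Cauchy--Schwarz inequality gives (1).

Let $v$ have height $i$ in $U$. If $e_1,\dots,e_i$ were all kept, then $\pi v=v$ has height $i$ in $U'$. Otherwise $\pi v$ lies in the span of the kept vectors among $e_1,\dots,e_i$, and its height is less than $i$.
\end{proof}

Suppose we are given finite-dimensional spaces $Z_z\subseteq\L^2(z;\cK)$ for all nodes. We then write $P_j$ for the operator that acts on each $z\in\cN_j$ as the orthogonal projection onto $Z_z$.

\begin{proposition}
\label{Prop: Projections}
Let $\theta\in(0,1]$. If $\Lambda$ is large enough in terms of $\theta$ and the data, then there are spaces $Z_z\subseteq\L^2(z;\cK)$ of dimension less than $n$ such that for all $z\in\cN_j$ with $j<J$ we have $Z_z\subseteq\bigoplus_{z'}Z_{z'}$ and
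\begin{align}
\label{Eq: Reproduce}
 \|(1-P_{j+1})R_{\theta\rho_j}^rf\|_z\le\tfrac14\|f\|_z\qquad(f\in H).
\end{align}
\end{proposition}

\begin{proof}
\textbf{Step 1}: \emph{The spaces}. Give each node of generation $0$ the empty list. If $z\in\cN_j$ has the list $U_z$ and $z'$ is a child of $z$, apply Lemma~\ref{Lem: Lists} with $x=x_{z'}$ and $\rho=\rho_j$ to obtain a list $U_{z'}$ and a map $\pi_{z'}$.

Let $z\in\cN_j$ and $v\in\dom(L^r)$. Along each path through $z$ put $v_j=v$ and $v_k=\pi_{z_k}v_{k-1}$ for $j<k\le J$. Define a function on $z$ by $(\Phi_zv)(z_J,y)=v_J(y)$, and set $Z_z=\Phi_z(\spn U_z)$. The map $\Phi_z$ is linear, so $\dim Z_z<n$. On a child $z'$ we have $\Phi_zv=\Phi_{z'}(\pi_{z'}v)\in Z_{z'}$. Step~2 will show that $\Phi_zv$ is square integrable. Therefore
\begin{align}
\label{Eq: Phi}
 \Phi_zv\in\bigoplus_{z'}Z_{z'}\qquad\text{for all }v\in\dom(L^r),
\end{align}
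and in particular the spaces are nested.

\textbf{Step 2}: \emph{The error}. The vector $v_{j+1}$ has height less than $n$, and by Lemma~\ref{Lem: Lists}~(2) every later change lowers the height. So along each path there are at most $n$ indices $k$ with $v_k\ne v_{k-1}$, however large $J$ is. Call them $\tau_1<\tau_2<\dots$, and put $\tau_0=j$. These are stopping times.

Let $d_0=v$ and $d_i=v_{\tau_i}-v_{\tau_i-1}$, with the convention that all terms involving $d_i$ vanish where $\tau_i$ is undefined. The vector $d_i$ is determined by the node $z_{\tau_i}$. Put
\begin{align*}
 a_i\coloneqq\bigl(\IE_z|d_i|^2_{x_{\tau_i},\rho_{\tau_i}}\bigr)^{1/2}\qquad(0\le i\le n).
\end{align*}
For $i\ge1$ we have $v_{\tau_i-1}=\sum_{l<i}d_l$, so Lemma~\ref{Lem: Lists}~(1) gives
\begin{align*}
 |d_i|_{x_{\tau_i},\rho_{\tau_i}}\le\sqrt n\,\eta\sum_{l<i}\ \max_{\tau_l<k\le J}|d_l|_{x_k,\rho_{k-1}}.
\end{align*}
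Apply Lemma~\ref{Lem: Maximal} to $d_l$ on each node at which $\tau_l$ stops. These nodes are disjoint, and we obtain $a_i\le\sqrt n\,\eta\,C_*\sum_{l<i}a_l$. By induction,
\begin{align*}
 a_1+\dots+a_n\le\eta'\,|v|_{x_z,\rho_j},\qquad\eta'\coloneqq(1+\sqrt n\,\eta\,C_*)^n-1.
\end{align*}
Now $\Phi_zv-v=\sum_{i\ge1}d_i(y)$. Using~\eqref{Eq: Average} on the nodes at which $\tau_i$ stops, we find $\IE_z|d_i(y)|^2\lesssim a_i^2$. Thus
\begin{align*}
 \|\Phi_zv-v\|_z\lesssim\eta'\,|z|^{1/2}|v|_{x_z,\rho_j}.
\end{align*}

\textbf{Step 3}: \emph{Conclusion}. Take $v=R_{\theta\rho_j}^rf$. By~\eqref{Eq: Wbound} and~\eqref{Eq: Tree} we have $|z|^{1/2}|v|_{x_z,\rho_j}\lesssim\theta^{-mr}\|f\|_z$. By~\eqref{Eq: Phi}, the left-hand side of~\eqref{Eq: Reproduce} is at most $\|\Phi_zv-v\|_z$. Since $\eta'\to0$ as $\Lambda\to\infty$, the claim follows.
\end{proof}

\section{Local problems and extrapolation}
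\label{Sec: Local}

\noindent The norms $\|\cdot\|_z$ on $H$ are mutually equivalent, though not uniformly so. Let $\widetilde H$ be the common completion. By~\eqref{Eq: Wbound}, the operators $R_\sigma$ and $R_\sigma^*$ extend to $\widetilde H$, and they tend strongly to the identity as $\sigma\to0$. It follows that $L$ and $L^*$ are closable in $\widetilde H$. We keep their names for the closures and call the domains $\cD$ and $\cD_*$. The estimates~\eqref{Eq: Wbound}, \eqref{Eq: Comm}, and~\eqref{Eq: Reproduce} extend by continuity.

Let $\theta>0$ satisfy $3\theta^m\le1$. At a node $z\in\cN_j$ we use the notation
\begin{align*}
 t=t_j\coloneqq(\theta\rho_j)^m,\qquad R\coloneqq(1+tL)^{-1},\qquad B=B_j\coloneqq\tfrac13+\tfrac83(1+3tL)^{-1},
\end{align*}
and we define the pairing
\begin{align*}
 \fb_z(u,v)\coloneqq(u,v)_z+(B\,tLu,\,tL^*v)_z\qquad(u\in\cD,\ v\in\cD_*).
\end{align*}
The operator $B=(3+tL)(1+3tL)^{-1}$ is chosen so that
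\begin{align}
\label{Eq: Algebra}
 R^2+(1-R)B(1-R)=(1+tL)(1+3tL)^{-1}=(3-2R)^{-1}.
\end{align}
By~\eqref{Eq: Wbound}, the map $g\mapsto u=Rg$ is a bijection from $\widetilde H$ onto $\cD$ with $\|g\|_z\simeq\|u\|_z+\|tLu\|_z$. The same holds for $R^*$ and $\cD_*$.

\begin{lemma}
\label{Lem: Two facts}
Let $\theta$ be small enough in terms of the data, and let $\Lambda$ and $P_j$ be as in Proposition~\ref{Prop: Projections}. Let $z\in\cN_j$.
\begin{enumerate}
\item If $j<J$, then for $u\in\cD$ and $v\in\cD_*$,
\begin{align*}
 \|u\|_z\lesssim\|P_{j+1}u\|_z+\|tLu\|_z,\qquad\|v\|_z\lesssim\|P_{j+1}v\|_z+\|tL^*v\|_z.
\end{align*}
\item We have $\fb_z(Rg,R^*h)=(S_zg,h)_z$ for $g,h\in\widetilde H$, where $S_z$ is invertible and $S_z$, $S_z^{-1}$ have norm $\lesssim1$ with respect to $\|\cdot\|_z$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $u-R^ru=(R+\dots+R^r)tLu$, so $\|u-R^ru\|_z\lesssim\|tLu\|_z$, and likewise for $v$ and $R^*$. With~\eqref{Eq: Reproduce} we get $\|(1-P_{j+1})u\|_z\le\frac14\|u\|_z+C\|tLu\|_z$. This proves the first estimate. For the second, apply~\eqref{Eq: Comm} $r$ times and then~\eqref{Eq: Reproduce}:
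\begin{align*}
 \|v\|_z^2&\le|(v,(R^*)^rv)_z|+C\|v\|_z\|tL^*v\|_z\\
 &\le|(R^rv,v)_z|+C\theta^\alpha\|v\|_z^2+C\|v\|_z\|tL^*v\|_z\\
 &\le(\tfrac14+C\theta^\alpha)\|v\|_z^2+C\|v\|_z\bigl(\|P_{j+1}v\|_z+\|tL^*v\|_z\bigr).
\end{align*}
For small $\theta$ the first term can be absorbed.

Next, $\fb_z(Rg,R^*h)=(Rg,R^*h)_z+(B(1-R)g,(1-R^*)h)_z$. By~\eqref{Eq: Comm} and~\eqref{Eq: Algebra}, the operator $S_z$ differs from $(3-2R)^{-1}$ by $O(\theta^\alpha)$ in norm. Both $3-2R$ and its inverse have norm $\lesssim1$, so (2) holds for small $\theta$.
\end{proof}

\begin{agreement}
We now fix $\theta$ as in Lemma~\ref{Lem: Two facts}, and then $\Lambda$ as in Proposition~\ref{Prop: Projections} with $\Lambda^{2m}\ge6$. Both depend only on the data, so implicit constants may depend on them.
\end{agreement}

\subsection*{The local problems}
Fix $f\in H$. By Lemma~\ref{Lem: Two facts}~(2), for every node $z$ there is a unique $u_z\in\cD$ with
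\begin{align}
\label{Eq: Local problem}
 \fb_z(u_z,v)=(f,v)_z\qquad(v\in\cD_*),
\end{align}
and it satisfies
\begin{align}
\label{Eq: A priori}
 \|u_z\|_z+\|tLu_z\|_z\lesssim\|f\|_z.
\end{align}
This bound can be summed over one generation. The goal of this section is a bound that can be summed over all generations.

\begin{proposition}
\label{Prop: Variation}
There are numbers $e_z\ge0$ with $\sum_{j<J}\sum_{z\in\cN_j}e_z^2\lesssim\|f\|^2$ such that for all $z\in\cN_j$ with $j<J$,
\begin{align*}
 \|t_jLu_z\|_z^2+\sum_{z'}\Bigl(\|u_{z'}-u_z\|_{z'}^2+\|t_{j+1}L(u_{z'}-u_z)\|_{z'}^2\Bigr)\lesssim e_z^2.
\end{align*}
\end{proposition}

For $z\in\cN_j$, $h\in\widetilde H$, and $X=(u,v)\in\cD\times\cD_*$ define the quadratic forms
\begin{align*}
 \fn_z(h)&\coloneqq2\|h\|_z^2-\|P_jh\|_z^2,\\
 \fp_z(X)&\coloneqq\|tLu\|_z^2+\|tL^*v\|_z^2,\\
 \fm_z(X)&\coloneqq\fn_z(u)+\fn_z(v)+\fp_z(X).
\end{align*}
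We have $\|h\|_z^2\le\fn_z(h)\le2\|h\|_z^2$, so $\fm_z$ makes $\cD\times\cD_*$ a Hilbert space. For $j<J$ put $\osc_z(h)\coloneqq\|(P_{j+1}-P_j)h\|_z$. Since the projections are nested,~\eqref{Eq: Tree} gives
\begin{align}
\label{Eq: Defects}
 \sum_{z'}\fn_{z'}(h)=\fn_z(h)-\osc_z(h)^2,\qquad\sum_{z'}\fp_{z'}=\Lambda^{-2m}\fp_z,\qquad\sum_{z'}\fm_{z'}\le\fm_z.
\end{align}

Let $T_z$ be the self-adjoint operator that represents the quadratic form $X\mapsto2\Re\fb_z(u,v)$ with respect to $\fm_z$. In the coordinates $u=Rg$, $v=R^*h$, this form is given by the block operator with zero diagonal and off-diagonal entries $S_z$ and $S_z^*$. By Lemma~\ref{Lem: Two facts}~(2) there is $\delta\gtrsim1$ such that the spectrum of every $T_z$ lies in $\{x\in\IR:\delta\le|x|\le1/\delta\}$.

Fix distinct numbers $s_1,\dots,s_{2n}>0$, depending only on the data, so small that $s_i\le\frac12$, $s_i\le\frac\delta2$, and $s_i\|Bh\|_z\le\frac12\|h\|_z$ for all $h$ and $z$. Consider the functionals
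\begin{align*}
 \cJ_z^i(X)\coloneqq\fn_z(u-f)+\fn_z(v)+\fp_z(X)+2s_i\Re\bigl[(u-f,v)_z+(B\,tLu,tL^*v)_z\bigr].
\end{align*}
They are non-negative, and their quadratic part is at least $\frac12\fm_z$. So $\cJ_z^i$ has a unique minimizer $X_z^i=(u_z^i,v_z^i)$, and
\begin{align}
\label{Eq: Pythagoras}
 \cJ_z^i(X)\ge\cJ_z^i(X_z^i)+\tfrac12\fm_z(X-X_z^i).
\end{align}

\begin{lemma}
\label{Lem: Telescope}
For $z\in\cN_j$ with $j<J$ put
\begin{align*}
 e_z^2\coloneqq\sum_{i=1}^{2n}\Bigl(\osc_z(u_z^i-f)^2+\osc_z(v_z^i)^2+\fp_z(X_z^i)+\sum_{z'}\fm_{z'}(X_z^i-X_{z'}^i)\Bigr).
\end{align*}
Then $\sum_{j<J}\sum_{z\in\cN_j}e_z^2\le16\,n\,\|f\|^2$.
\end{lemma}

\begin{proof}
The term $(u-f,v)_z$ is the sum of the corresponding terms for the children. At every node, the term containing $B$ contributes at most half of $\fp$ in modulus. Since $\frac12-\frac32\Lambda^{-2m}\ge\frac14$, we get from~\eqref{Eq: Defects} that
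\begin{align*}
 \cJ_z^i(X)\ge\osc_z(u-f)^2+\osc_z(v)^2+\tfrac14\fp_z(X)+\sum_{z'}\cJ_{z'}^i(X).
\end{align*}
Take $X=X_z^i$ and apply~\eqref{Eq: Pythagoras} at each child. This yields
\begin{align*}
 \tfrac14e_z^2\le\sum_i\Bigl(\min\cJ_z^i-\sum_{z'}\min\cJ_{z'}^i\Bigr).
\end{align*}
The sum over all nodes telescopes. Finally, $0\le\min\cJ_z^i\le\cJ_z^i(0)\le2\|f\|_z^2$, and $\sum_{z\in\cN_0}\|f\|_z^2=\|f\|^2$.
\end{proof}

\subsection*{Extrapolation}
Put $X_z^\infty\coloneqq(u_z,0)$, and let $X_z^0$ minimize $\fn_z(u-f)+\fn_z(v)+\fp_z(X)$. By~\eqref{Eq: Local problem}, the functional $\cJ_z^i$ differs by a constant from $\fm_z(X-X_z^0)+2s_i\Re\fb_z(u-u_z,v)$. Its Euler--Lagrange equation is $X_z^i-X_z^0+s_iT_z(X_z^i-X_z^\infty)=0$, that is,
\begin{align}
\label{Eq: Resolvent form}
 X_z^i-X_z^\infty=(1+s_iT_z)^{-1}(X_z^0-X_z^\infty).
\end{align}
The next lemma uses this formula to show that if the minimizers are almost affinely dependent, then $X_z^\infty$ almost lies in their affine span.

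\begin{lemma}
\label{Lem: Rational}
For every unit vector $c\in\IC^{2n}$ with $\sum_ic_i=0$ there is $c'\in\IC^{2n}$ with $|c'|\lesssim1$ such that at every node $z$,
\begin{align*}
 \fm_z\Bigl(X_z^\infty-\sum_ic_i'X_z^i\Bigr)\lesssim\fm_z\Bigl(\sum_ic_iX_z^i\Bigr).
\end{align*}
\end{lemma}

\begin{proof}
For $a\in\IC^{2n}$ put $\varrho_a(x)=\sum_ia_i/(1+s_ix)$ and $\Pi_a(x)=\varrho_a(x)\prod_i(1+s_ix)$. By partial fractions, $a\mapsto\Pi_a$ is a linear isomorphism onto the polynomials of degree less than $2n$, and $\Pi_a(0)=\sum_ia_i$. Factor $\Pi_c$ according to the size of its zeros $x_l$:
\begin{align*}
 \Pi_c(x)=A\prod_{|x_l|\le\delta/2}(x-x_l)\prod_{|x_l|>\delta/2}\Bigl(1-\frac{x}{x_l}\Bigr).
\end{align*}
The coefficients of both products are $\lesssim1$. As $|c|=1$, it follows that $|A|\gtrsim1$. Define $c'$ by requiring that $\Pi_{c'}$ be the second product. Then $|c'|\lesssim1$ and $\sum_ic_i'=1$. For $|x|\ge\delta$ the first product has modulus $\gtrsim1$. So $|\varrho_{c'}|\lesssim|\varrho_c|$ on the spectrum of $T_z$. By~\eqref{Eq: Resolvent form},
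\begin{align*}
 \sum_ic_i'X_z^i-X_z^\infty=\varrho_{c'}(T_z)(X_z^0-X_z^\infty),\qquad\sum_ic_iX_z^i=\varrho_c(T_z)(X_z^0-X_z^\infty).
\end{align*}
The spectral theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop: Variation}]
Take $e_z$ from Lemma~\ref{Lem: Telescope}, and fix $z\in\cN_j$ with $j<J$. Since $\dim Z_z\le n-1$, the conditions
\begin{align*}
 \sum_ic_i=0,\qquad\sum_ic_iP_ju_z^i=0\quad\text{on }z,\qquad\sum_ic_iP_jv_z^i=0\quad\text{on }z
\end{align*}
amount to at most $2n-1$ linear equations. Let $c\in\IC^{2n}$ be a unit vector solving them, and put $X=(u,v)=\sum_ic_iX_z^i$. Then $u=\sum_ic_i(u_z^i-f)$, so $\|P_{j+1}u\|_z=\osc_z(u)\le e_z$. In the same way $\|P_{j+1}v\|_z\le e_z$ and $\fp_z(X)\le e_z^2$. Lemma~\ref{Lem: Two facts}~(1) gives $\fm_z(X)\lesssim e_z^2$. By~\eqref{Eq: Defects} and the definition of $e_z$, the same coefficients work for the children:
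\begin{align*}
 \sum_{z'}\fm_{z'}\Bigl(\sum_ic_iX_{z'}^i\Bigr)\le2\sum_{z'}\fm_{z'}(X)+2\sum_i\sum_{z'}\fm_{z'}(X_{z'}^i-X_z^i)\lesssim e_z^2.
\end{align*}
Let $c'$ be given by Lemma~\ref{Lem: Rational}, and put $Y_\zeta=X_\zeta^\infty-\sum_ic_i'X_\zeta^i$ for $\zeta=z$ and for the children $\zeta=z'$. Then $\fm_z(Y_z)+\sum_{z'}\fm_{z'}(Y_{z'})\lesssim e_z^2$. From the identities
\begin{align*}
 X_z^\infty=Y_z+\sum_ic_i'X_z^i,\qquad X_{z'}^\infty-X_z^\infty=Y_{z'}-Y_z+\sum_ic_i'(X_{z'}^i-X_z^i)
\end{align*}
and~\eqref{Eq: Defects} we conclude that $\fp_z(X_z^\infty)+\sum_{z'}\fm_{z'}(X_{z'}^\infty-X_z^\infty)\lesssim e_z^2$. This is the claim.
\end{proof}

\section{Conclusion of the proof of Theorem~\ref{Thm: Main}}
\label{Sec: Conclusion}

\noindent We now assemble the functions $u_z$ into a decomposition of $f$ whose pieces are localized in the spectrum of $L$.

\begin{proof}[Proof of Proposition~\ref{Prop: QE}]
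\textbf{Step 1}: \emph{The decomposition}. Put $\eps_j^2=\sum_{z\in\cN_j}e_z^2$ for $0\le j<J$, and $\eps_{-1}=\eps_J=\|f\|$. Then $\sum_j\eps_j^2\lesssim\|f\|^2$. For $0\le j\le J$ define
\begin{align*}
 f_j\coloneqq\sum_{z\in\cN_j}w_zu_z,\qquad h_j\coloneqq\sum_{z\in\cN_j}w_z\,B_jt_jLu_z.
\end{align*}
The weights of one generation sum to $1$. So Jensen's inequality gives $\|\sum_zw_zg_z\|^2\le\sum_z\|g_z\|_z^2$ for any $g_z\in\widetilde H$. By~\eqref{Eq: A priori} and Proposition~\ref{Prop: Variation} we obtain $f_j,h_j\in H$ and $\|h_j\|\lesssim\eps_j$.

Let $v$ belong to the domain of $L^*$ in $H$. Summing~\eqref{Eq: Local problem} over $\cN_j$ gives $(f-f_j,v)=(h_j,t_jL^*v)$. Hence $h_j\in\dom(L)$ and
\begin{align}
\label{Eq: Range}
 f-f_j=t_jLh_j.
\end{align}
Put $\Delta_0=f_0$ and $\Delta_j=f_j-f_{j-1}$ for $1\le j\le J$.

\textbf{Step 2}: \emph{Scales $\rho_j<\rho\le\rho_0$}. Here $j\ge1$, and~\eqref{Eq: Range} gives $\Delta_j=L(t_{j-1}h_{j-1}-t_jh_j)$. Since $\rho^mR_\rho L=1-R_\rho$ on $\dom(L)$,
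\begin{align*}
 \|R_\rho\Delta_j\|\lesssim(\rho_j/\rho)^m(\eps_{j-1}+\eps_j).
\end{align*}

\textbf{Step 3}: \emph{Scales $\rho\le\rho_j$}. By~\eqref{Eq: Tree} we have $\Delta_j=\sum_{z\in\cN_j}w_zg_z$. Here $g_z=u_z$ if $j=0$, and otherwise $g_z$ is the difference of $u_z$ and the solution at the parent of $z$. By~\eqref{Eq: A priori} and Proposition~\ref{Prop: Variation},
\begin{align*}
 \sum_{z\in\cN_j}\bigl(\|g_z\|_z^2+\|\rho_j^mLg_z\|_z^2\bigr)\lesssim\eps_{j-1}^2.
\end{align*}
Let $v\in H$. Using~\eqref{Eq: Comm}, the identity $(1-R_\rho)g_z=\rho^mR_\rho Lg_z$, and~\eqref{Eq: Wbound}, we find
\begin{align*}
 |((1-R_\rho)\Delta_j,v)|&\le\sum_{z\in\cN_j}|(g_z,(1-R_\rho^*)v)_z|\\
 &\lesssim\sum_{z\in\cN_j}\bigl(\|\rho^mLg_z\|_z+(\rho/\rho_j)^\alpha\|g_z\|_z\bigr)\|v\|_z.
\end{align*}
With $\nu=\min(\alpha,m)$, the Cauchy--Schwarz inequality gives $\|(1-R_\rho)\Delta_j\|\lesssim(\rho/\rho_j)^\nu\eps_{j-1}$.

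\textbf{Step 4}: \emph{Summation}. By~\eqref{Eq: OD} we have $\|R_\rho\|\lesssim1$ for $\rho<\rho_*$. Since $f_J=\sum_j\Delta_j$, Steps~2 and~3 show for $\rho\le\rho_0$ that
\begin{align*}
 \|\Psi_\rho f_J\|\lesssim\sum_{j=0}^J\min\Bigl(\frac{\rho}{\rho_j},\frac{\rho_j}{\rho}\Bigr)^\nu(\eps_{j-1}+\eps_j).
\end{align*}
Schur's test yields $\int_0^{\rho_0}\|\Psi_\rho f_J\|^2\d\rho/\rho\lesssim\|f\|^2$, uniformly in $J$ and $\rho_0$. By~\eqref{Eq: Range} we also have $\|\Psi_\rho(f-f_J)\|\lesssim(\rho_J/\rho)^m\|f\|$. Let $J\to\infty$, use Fatou's lemma, and then let $\rho_0\to\rho_*$. This proves the estimate for $\Psi_\rho$.

\textbf{Step 5}: \emph{The adjoint}. After Lemma~\ref{Lem: Two facts}, we used only that lemma, the estimates~\eqref{Eq: OD}, \eqref{Eq: Wbound}, and~\eqref{Eq: Comm}, and the fact that the spaces $Z_z$ are nested and have dimension less than $n$. All of these hold with $L$ and $L^*$ interchanged and with the same spaces $Z_z$. Indeed, part~(1) of the lemma is symmetric, and the proof of part~(2) used only~\eqref{Eq: Wbound} and~\eqref{Eq: Comm}. So the same argument gives the estimate for $\Psi_\rho^*$.
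\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm: Main}]
Proposition~\ref{Prop: QE} controls the part $t<\rho_*^m$ of the integral in~\eqref{Eq: McIntosh}. If $\rho_*=\infty$, then $L$ is injective by Remark~\ref{Rem: Assumption}, and we are done. If $L$ is invertible, then $\|\psi(tL)\|=O(1/t)$, which controls the remaining part. Finally, $\eps+L$ is invertible, and the resolvent identity gives $\|\psi(t(\eps+L))-\psi(tL)\|=O(t)$ as $t\to0$. So~\eqref{Eq: McIntosh} holds for $\eps+L$.
\end{proof}

\section{Some additional results}
\label{Sec: Additional}

\subsection{The calculus on \texorpdfstring{$\L^p$}{Lp}}

\begin{corollary}
\label{Cor: Lp}
Let $\Omega\subseteq\IR^d$ be measurable and let $L$ be sectorial of angle $\omega<\pi/2$ in $\L^2(\Omega)$. Suppose that for every $\vartheta>\omega$ the kernels of $e^{-\zeta L}$, $|\arg\zeta|<\pi/2-\vartheta$, satisfy~\eqref{Eq: Poisson} with $t=|\zeta|$ and a constant depending on $\vartheta$. Then $\|\varphi(L)f\|_p\le C_{p,\mu}\|\varphi\|_\infty\|f\|_p$ for all $1<p<\infty$, all $\mu\in(\omega,\pi)$, and all bounded holomorphic functions $\varphi$ on the sector $|\arg\zeta|<\mu$.
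\end{corollary}

\begin{proof}
Duong and McIntosh~\cite[Thm.~6]{DM} proved this under the additional hypothesis that $L$ has a bounded $\Hi$-calculus on $\L^2(\Omega)$. That hypothesis holds by Corollary~\ref{Cor: Kernel}.
\end{proof}

\subsection{Mixed problems with indefinite weights}

In Example~\ref{Ex: Mixed}, let $\Omega$ be bounded and let $a$ and $b$ be Hermitian. The model case is the Laplacian with mixed boundary conditions and an arbitrary measurable function $b\colon\Omega\to\{-1,1\}$. As $V$ is extendable, it embeds compactly into $\L^2$. So $A^{-1}b$ is compact, self-adjoint, and injective on $V$ with the inner product $a$. Hence $V$ has an $a$-orthogonal basis $(\chi_i)_i$ with $A\chi_i=\lambda_ib\chi_i$ and real $\lambda_i\neq0$. We normalize it so that $(b\chi_i,\chi_l)=\delta_{il}\sgn\lambda_i$.

Whether such eigenfunctions form a Riesz basis of $\L^2$ is a classical question, which underlies half-range completeness~\cite{Beals}. For Sturm--Liouville operators with a symmetry, Kostenko~\cite{Kostenko} showed that a resolvent bound decides it. For the present class of weights this is true in every dimension and for every sign pattern.

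\begin{corollary}
\label{Cor: Riesz}
The sequence $(\chi_i)_i$ is a Riesz basis of $\L^2(\Omega;\IC^N)$ if and only if the operators $(b+itA)^{-1}$, $t\in\IR$, are uniformly bounded on $\L^2(\Omega;\IC^N)$.
\end{corollary}

\begin{proof}
Let $L=b^{-1}A$, so that $(1+itL)^{-1}=(b+itA)^{-1}b$. The eigenvalues are real, so the condition is necessary.

Conversely, the condition says that $L$ is bisectorial. In particular, $iL=(-ib)^{-1}A$ is sectorial, and it satisfies~\eqref{Eq: McIntosh} by Example~\ref{Ex: Mixed}. Thus $L$ and $L^*$ satisfy quadratic estimates for auxiliary functions that vanish identically on neither half of the bisector. By the bisectorial form of McIntosh's theorem~\cite{ADM}, all bounded holomorphic functions on a larger bisector act boundedly. In particular, $\sgn(L)$ is bounded.

The operator $G=b\sgn(L)$ is then bounded and invertible, and $(G\chi_i,\chi_l)=\delta_{il}$. The span of the $\chi_i$ is dense in $\L^2$, so $G$ is positive. Therefore $(G\,\cdot\,,\cdot)$ is an equivalent inner product, for which $(\chi_i)_i$ is an orthonormal basis.
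\end{proof}

\end{document}
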